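\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bY}{\mathsf{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ffi}{\mathfrak{i}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\uY}{\underline{Y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\vol}{vol}
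\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title{The stable trace formula for covers of Chevalley groups:\\ the elliptic terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split, simply connected semisimple group over a number field $F$ containing the $m$-th roots of unity, and let $\tilde G$ be a Brylinski--Deligne cover of $G(\A_F)$ of degree $m$. For every $G$ and every $m$, we stabilize the elliptic semisimple terms of the genuine trace formula of $\tilde G$, singular terms included. To do so we define endoscopic data and transfer factors for $\tilde G$. We prove the transfer of orbital integrals at all places, the fundamental lemma for the unit at almost all places, and the equi-singular transfer.
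\end{abstract}

\begin{flushleft}
\small MSC classification: \textbf{11F72}, 11F70, 22E35, 14F22.
\end{flushleft}

\tableofcontents

\section{Introduction}
Let $F$ be a number field with ring of ad\`eles $\A$, and let $G$ be a split, simply connected semisimple $F$-group. Before the trace formula of $G(\A)$ can be compared with that of another group, its terms have to be rewritten by means of stable orbital integrals on endoscopic groups. For the elliptic terms this was done by Langlands \cite{Lan83} and Kottwitz \cite{Ko86}. Their local hypotheses are now theorems of Shelstad, Waldspurger and Ng\^o.

Suppose that $F$ contains the $m$-th roots of unity. A Weyl-invariant integral quadratic form $Q$ on the coroot lattice determines a central extension $\tilde G$ of $G(\A)$ of degree $m$, split over $G(F)$. These are the covers of Matsumoto \cite{Mat69} and Brylinski--Deligne \cite{BD01}. They have a trace formula \cite{Li14} and a dual group $\tilde G^\vee$ \cite{We18}. Their stabilization has been obtained in few cases.

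For the double cover of $\Sp(2n)$, W.-W.~Li \cite{Li11} proved the transfer and the fundamental lemma, following the work of Adams \cite{Ad98} and Renard \cite{Re99} over $\R$. He then stabilized the elliptic terms \cite{Li15} and later the entire trace formula \cite{Li21}. His transfer factors are built from the character of the Weil representation. In higher degree, unpublished work of Hiraga and Ikeda treats the regular elliptic terms for $\SL(2)$; see the introduction of \cite{Li20}. Notions of stable conjugacy, with applications to supercuspidal packets, have been given by Li \cite{Li20} for all covers of $\Sp(2n)$ and by Le and Zhao \cite{LZ26} for tame covers. We also mention the comparisons of Flicker--Kazhdan \cite{FK86} for covers of $\mathrm{GL}(n)$ and of Adams--Herb \cite{AH10} for real double covers. To our knowledge, endoscopic transfer and stabilization were open for $\Sp(2n)$ as soon as $n\geq2$ and $m\geq3$.

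We extend the main theorem of \cite{Li15} to all $G$, all $Q$ and all $m$. The result (Theorem \ref{thm:main}) reads
\[
T^{\tilde G}_{\mathrm{ell}}(f)=\sum_{\bH}\iota(\tilde G,\bH)\,ST^{\bH}_{\mathrm{equi,ell}}(f^{\bH})
\]
for every factorizable anti-genuine test function $f$. Here:
\begin{itemize}
\item $T^{\tilde G}_{\mathrm{ell}}$ is the sum of all the elliptic semisimple terms of the trace formula, with Tamagawa measures;
\item $\bH$ runs over the elliptic endoscopic data, defined by means of $\tilde G^\vee$; each of them gives a quasi-split linear group $H$ and a coset of $H$ in a larger reductive group, also written $\bH$;
\item $f^{\bH}\in C_c^\infty(\bH(\A))$ is a transfer of $f$, whose existence is part of the result;
\item $ST^{\bH}_{\mathrm{equi,ell}}$ is $\tau(H)$ times the sum of the stable orbital integrals over the elliptic equi-singular classes of $\bH(F)$;
\item $\iota(\tilde G,\bH)=\tau(H)^{-1}|\Out(\bH)|^{-1}$, where $\tau$ is the Tamagawa number.
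\end{itemize}
For $G=\Sp(2n)$ and any even $m$, the groups are the $\SO(2n'+1)\times\SO(2n''+1)$ with $n'+n''=n$, and the coefficients are those of \cite{Li15}. For odd $m$ the groups are the $\Sp(2n')\times\SO(2n'')$. See Example \ref{ex:Sp}.

In general there is no Weil representation to work with. Moreover, elements that commute in $G$ need not commute in the cover. We use instead the class $c\in H^3(G,\mu_m)$ from which Deligne \cite{De96} constructs the cover. A trivialization of $c$ on a conjugacy class lifts all the rational, local and adelic points of that class to the cover, in a coherent way. These trivializations replace the characters $\kappa$ of ordinary endoscopy. Geometrically they are parametrized by an extension $\cK$ of the maximal torus of $G$ by the torsion of the dual torus. The connected components of $\cK$ are indexed by elements of $\tilde G^\vee$, and they are the maximal tori of the spaces $\bH$.

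The proof has a global step and a local step.
\begin{enumerate}
\item \emph{Pre-stabilization.} A class on which $c$ can be trivialized is handled by the formula of Kottwitz and Labesse. Any other class contributes zero. It may still contain elements with non-zero adelic orbital integrals, and these cancel because of a Brauer--Manin obstruction.
\item \emph{Transfer.} We normalize the transfer factor along the Steinberg section, so that the product formula holds by construction. The main point is that this factor descends, near every semisimple element, to a Langlands--Shelstad factor on a Lie algebra.
\end{enumerate}

Several ideas are borrowed. The reduction to standard and non-standard endoscopy for Lie algebras is Waldspurger's \cite{Wa08}, and was applied to the double cover in \cite{Li11,Li15}. Cosets like $\bH$ occur in \cite{MW16}. Our normalization imitates Kottwitz's theorem on the Kostant section \cite{Ko99}. The \'etale approach to covers has been developed by Zhao \cite{Zh22}, and the relation between Kottwitz's invariants and Brauer classes appears in \cite{CX09}. The topological computation behind $\cK$ is familiar from the theory of the basic gerbe \cite{Me03}.

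We do not treat non-split or non-simply-connected groups, the non-elliptic terms, or the fundamental lemma for the whole Hecke algebra. We also do not compare our transfer factors with those of \cite{Li11}; see Remark \ref{rem:normalization}.

\subsection*{Organization of this article}
In \S\ref{sec:covers} we recall the covers and compute $\cK$. Endoscopic data are defined in \S\ref{sec:endoscopy}. Transfer factors are defined in \S\ref{sec:statements}, where the three local theorems are stated. Granting these, we prove the main theorem in \S\ref{sec:stabilization}. The local theorems are proved in \S\S\ref{sec:descent}--\ref{sec:equi}.

\subsection*{Conventions}
\paragraph*{Fields.} The letter $k$ stands for $F$ or one of its completions, $\Gamma$ for its absolute Galois group, and $\bar V$ for the base change of a $k$-variety $V$ to $\bar k$. We fix an embedding $\bar F\subset\C$. Put $\Lambda=\varinjlim\mu_N$, so that $H^2(k,\Lambda)=\Br(k)$. For local $k$ we view $\Br(k)$ inside the unit circle $\mathbb S^1$ by $\exp(2\pi i\inv_k)$.

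\paragraph*{Groups.} Fix a split maximal torus $T\subset G$, with cocharacter lattice $\bY$, roots $\Phi$ and Weyl group $W$. Put $\fc=T/W$ and $\hat T=\Hom(\bY,\Q/\Z)$. Connected centralizers are written $G_\delta$. For $t\in T$, the roots of $G_t$ form the set $\Phi_t=\{\alpha:\alpha(t)=1\}$. Since $G$ is simply connected, the centralizer of $t$ is connected, and its stabilizer in $W$ is $W(\Phi_t)$. We write $D$ for Weyl discriminants and $e(\cdot)$ for Kottwitz signs.

\section{Covers and cohomology}\label{sec:covers}
\subsection{Lifts}
The group $G(\C)$ is $2$-connected and $\mu_m\subset F$. So the classes of $H^3(G,\mu_m)$ that vanish at $1$ are the same as the classes of $H^3(G(\C),\frac1m\Z/\Z)$. Fix such a class $c$. There is a $W$-invariant integral quadratic form $Q$ on $\bY$ such that $c$ takes the value $Q(\alpha^\vee)/m$ on the subgroup $\SU(2)_\alpha$ attached to any root $\alpha$. Every $Q$ arises in this way. The associated bilinear form satisfies $B(y,\alpha^\vee)=Q(\alpha^\vee)\alpha(y)$.

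Extend $c$ over $\fo_F[1/N]$ for a suitable $N$. Let $C^\bullet$ be an injective resolution of $\Lambda$ on the big \'etale site of this ring, and represent $c$ by a cocycle in $C^3(G)$ that vanishes at $1$.

\begin{definition}
A \emph{lift} of a morphism $g:V\to G$ is an element $b\in C^2(V)/dC^1(V)$ such that $db=g^*c$. The set of lifts is denoted by $\cP(V,g)$, or by $\cP(V)$ if $V\subset G$. With coefficients in $\mu_m$ we obtain a set $\cP_m(V,g)$, which maps to $\cP(V,g)$.
\end{definition}

The set $\cP(V,g)$ is either empty or a torsor under $H^2(V,\Lambda)$, and it is functorial in $V$. We write $b(x)$ for the pull-back of $b$ to a point $x$. The pull-back $\bar b$ to $\bar V$ is the \emph{geometric class} of $b$.

\begin{lemma}\label{lem:lift}
Let $V$ be a $k$-variety such that $\bar V$ is connected and simply connected. Let $x\in V(k)$ and $\tilde g\in\cP(k,g(x))$. Then $b\mapsto\bar b$ is a bijection from the set of lifts with $b(x)=\tilde g$ onto $\cP(\bar V,g)^\Gamma$. The same holds for $\cP_m$, and for $H^2(V,\Lambda)$ (the case $c=0$).
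\end{lemma}
\begin{proof}
Let $\cE$ be the cone of $g^*c:\Z[-3]\to C^\bullet$. Then $\cP(V,g)$ is a fibre, over a generator, of the map $H^2(V,\cE)\to H^0(V,\Z)$. As $H^0(\bar V,\cE)=\Lambda$ and $H^1(\bar V,\cE)=0$, the Hochschild--Serre spectral sequence gives an exact sequence
\[
0\to H^2(k,\Lambda)\to H^2(V,\cE)\to H^2(\bar V,\cE)^\Gamma\to H^3(k,\Lambda).
\]
Map it by $x^*$ to the same sequence for $\operatorname{Spec}k$. Since $\tilde g$ exists, the last arrow vanishes on $\cP(\bar V,g)^\Gamma$. The lifts with a given geometric class form a torsor under $H^2(k,\Lambda)$, and $x^*$ identifies this torsor with $\cP(k,g(x))$.
\end{proof}

In particular, on a power of $G$ or on an affine space, a lift is determined by its value at one rational point. Every $g\in G(k)$ is a product of unipotent elements, so it is joined to $1$ by a morphism from an affine space. Hence $\cP_m(k,g)\neq\emptyset$.

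On $G\times G$, the cocycle $\mathrm{mult}^*c-\mathrm{pr}_1^*c-\mathrm{pr}_2^*c$ is cohomologous to zero by the K\"unneth formula. Write it as $d\eta$ with $\eta(1,1)=0$. The cochain $\eta$ is unique up to a coboundary. Given lifts $b,b'$ of $g,g':V\to G$ and a morphism $x:V\to G$, put
\[
bb'=b+b'+(g,g')^*\eta,\qquad xbx^{-1}=b+(x,g)^*\eta-(xgx^{-1},x)^*\eta .
\]
These are lifts of $gg'$ and $xgx^{-1}$. The product is associative and conjugation is an action, by the uniqueness statement on $G^3$.

Thus $\bigsqcup_g\cP_m(k,g)$ is a central extension of $G(k)$ by $H^2(k,\mu_m)$. For $k=F_v$ it yields a cover of degree $m$, topologized so that lifts give continuous maps on $k$-points. This is Deligne's construction \cite{De96}. As $c$ varies it gives exactly the Brylinski--Deligne covers of degree $m$; see \cite[\S\S9--10]{BD01} and \cite{Zh22}. We denote by $\tilde G_v$ its push-out to an extension by $\mathbb S^1$, which contains all the $\cP(F_v,g)$. This does not change the space of anti-genuine test functions, those with $f(z\tilde g)=z^{-1}f(\tilde g)$.

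For almost all $v$, each element of $K_v=G(\fo_v)$ has a unique lift over $\fo_v$, because $H^i(\fo_v,\Lambda)=0$ for $i\geq2$. This splits the cover over $K_v$. Let $f_{K_v}$ be the anti-genuine function supported above $K_v$ and equal to $1$ on $K_v$. We obtain the adelic cover $\tilde G$. By the reciprocity law, the lifts over $F$ define a splitting $G(F)\subset\tilde G$. Any lift $b\in\cP(V,g)$ over $F$ extends over almost all $\fo_v$. It therefore defines a continuous map
\begin{equation}\label{eq:adelic}
b:V(\A)\to\tilde G,\qquad\text{with } b(x)=g(x)\in G(F)\text{ for }x\in V(F).
\end{equation}

Suppose that $G$ acts on $V$ and that $g$ is equivariant. Then every lift $b$ satisfies
\begin{equation}\label{eq:equivariance}
b(xy)=x\,b(y)\,x^{-1}\qquad(x\in G,\ y\in V(k)).
\end{equation}
Indeed, as functions of $x$, both sides are lifts of the same morphism $G\to G$, and they agree at $x=1$.

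Finally, for $X\in\mathfrak g(k)$ such that $\exp(X/m)$ is defined, put
\[
\Exp(X)=\tilde y^{\,m},\qquad\tilde y\in\cP_m(k,\exp(X/m)).
\]
This does not depend on $\tilde y$. It is a continuous and equivariant lift of $\exp$, and it lies in $K_v$ whenever $\exp(X/m)$ does.

\subsection{Lifts of conjugacy classes}
Let $\mathcal T\to V$ be a torsor under a $k$-torus $R$, and let $\kappa\in\Hom(X_*(R),\Q/\Z)^\Gamma$. For suitable $N$, view $\kappa$ as a homomorphism $R[N]\to\mu_N$ and apply it to the Kummer class of $\mathcal T$. This gives a class $\langle\mathcal T,\kappa\rangle\in H^2(V,\Lambda)$. Its values at points over a local field are given by the Tate--Nakayama pairing. The torsor $G\to G/T$ identifies $H^2(\overline{G/T},\Lambda)$ with $\hat T$.

For $t\in T(\bar k)$, let $O_t\simeq G/G_t$ be its conjugacy class. Over $\C$, the homotopy exact sequences give
\begin{equation}\label{eq:topology}
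\pi_1(O_t)=1,\qquad H_2(O_t,\Z)=\bY/\Z\Phi_t^\vee,\qquad H_3(O_t,\Z)=0.
\end{equation}
For the last equality, note that $\pi_2(G_t/T)=\Z\Phi_t^\vee$ injects into $\pi_2(G/T)=\bY$. So $\pi_3(G/T)\to\pi_3(O_t)$ is onto. By the Hurewicz theorem, $H_3(G/T)\to H_3(O_t)$ is onto as well, and $H_3(G/T)=0$. In particular $H^3(\bar O_t,\Lambda)=0$ and $\cP(\bar O_t)\neq\emptyset$.

Define
\[
\cK_t=\cP(\overline{G/T},\ x\mapsto xtx^{-1}).
\]
These sets are the fibres of an \'etale $\hat T$-torsor $\cK\to T$ defined over $F$, cut out in $\mathrm R^2\mathrm{pr}_*\cE$ for the map $T\times G/T\to G$. The product of lifts makes $\cK$ a group. The action $w(t,x)=(wtw^{-1},xw^{-1})$ induces an action of $W$ on $\cK$.

Let $p\in\cK_t$. The map $x\mapsto xtx^{-1}$ is constant on $G_t/T$, so $p$ restricts to an element
\[
\kappa_p\in H^2(\overline{G_t/T},\Lambda)=\Hom(\Z\Phi_t^\vee,\Q/\Z).
\]
Put $\Phi_p=\{\alpha\in\Phi_t:\kappa_p(\alpha^\vee)=0\}$. We call $p$ \emph{equi-singular} if $\Phi_p=\Phi_t$. As usual \cite{We18}, set
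\[
\bY^\sharp=\{y\in\bY:B(y,\bY)\subset m\Z\},\qquad T^\sharp=\bY^\sharp\otimes\mathbb G_m,\qquad n_\alpha=\frac{m}{\gcd(m,Q(\alpha^\vee))}.
\]
The isogeny $T^\sharp\to T$ identifies the Lie algebra of $T^\sharp$ with $\ft$. Its kernel $\bY/\bY^\sharp$ is killed by $m$, hence constant over $F$.

\begin{proposition}\label{prop:K}
After replacing $Q$ by $-Q$ if the orientation conventions require it, the following hold.
\begin{enumerate}
\item[(i)] The group $\cK(\C)$ consists of the pairs $[u,\xi]$ with $u\in\bY\otimes\C$ and $\xi\in\hat T$, subject to
\[
[u+y,\xi]=[u,\xi+B(y,\cdot)/m]\qquad(y\in\bY).
\]
The point $[u,\xi]$ lies over $\exp(2\pi iu)$. Thus $\cK$ is a quotient of $T^\sharp\times\hat T$ by $\bY/\bY^\sharp$. This description respects the $F$-structure, the group law and the action of $W$.
\item[(ii)] If $p=[u,\xi]$ and $\alpha(u)\in\Z$, then $\kappa_p(\alpha^\vee)=\xi(\alpha^\vee)+Q(\alpha^\vee)\alpha(u)/m$.
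\item[(iii)] The group $W(\Phi_p)$ fixes $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may compute with singular cohomology. Let $[u,\xi]$ be the parallel transport of $\xi\in\hat T=\cK_1$ along the path $r\mapsto\exp(2\pi iru)$, $0\leq r\leq1$.

It is enough to prove (ii) for $\xi=0$. The sphere $\Sigma=\SU(2)_\alpha/\mathrm U(1)$ represents $\alpha^\vee\in H_2(G/T)$. The map
\[
[0,1]\times\Sigma\to G(\C),\qquad(r,x)\mapsto x\exp(2\pi iru)x^{-1}
\]
collapses both ends, so it defines a map $S^3\to G(\C)$. By Stokes' formula, $\kappa_p(\alpha^\vee)$ is the value of $c$ on this sphere, up to a universal sign. Write $u=\frac12\alpha(u)\alpha^\vee+u'$. The factor $\exp(2\pi iru')$ commutes with $\SU(2)_\alpha$ and can be removed by a homotopy. What remains is the map $g\mapsto g^{\alpha(u)}$ of $\SU(2)_\alpha$, which has degree $\alpha(u)$. This proves (ii).

Take $u=y\in\bY$ in (ii). The coroots span $\bY$, so $[y,0]=B(y,\cdot)/m$ in $\cK_1$. This is the monodromy stated in (i). An isomorphism between pointed torsors over a connected base is unique. Applied over $T$ and over $T\times T$, this gives the three compatibilities.

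For $\alpha\in\Phi_t$, the reflection $s_\alpha$ sends $[u,\xi]$ to
\[
[u-\alpha(u)\alpha^\vee,\ \xi-\xi(\alpha^\vee)\alpha]=[u,\ \xi-\kappa_p(\alpha^\vee)\alpha].
\]
This proves (iii).
\end{proof}

Let $R=gTg^{-1}$ be a maximal $k$-torus and $\delta=gtg^{-1}\in R(k)$. Let $w_\sigma\in W$ be the image of $g^{-1}\sigma(g)$, for $\sigma\in\Gamma$. By Lemma \ref{lem:lift}, the geometric classes of the lifts of $G/R\to G$, $x\mapsto x\delta x^{-1}$, are the points $p\in\cK_t$ such that $w_\sigma\sigma(p)=p$ for all $\sigma$.

\begin{corollary}\label{cor:pairs}
Consider the pairs $(O,\bar b)$, where $O$ is a geometric semisimple class defined over $k$ and $\bar b\in\cP(\bar O)^\Gamma$. They are in natural bijection with the $\Gamma$-stable $W$-orbits of equi-singular points of $\cK(\bar k)$.
\end{corollary}
\begin{proof}
By \eqref{eq:topology}, pull-back along $G/T\to O_t$ identifies $\cP(\bar O_t)$ with a coset of the annihilator of $\Phi_t^\vee$ in $\hat T$. On this coset $\kappa_p=0$, so it is the set of all equi-singular points of $\cK_t$. These points are fixed by the stabilizer $W(\Phi_t)$ of $t$. We obtain a canonical bijection over $\bar k$, and we take its $\Gamma$-invariants.
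\end{proof}

\section{Endoscopy}\label{sec:endoscopy}
\subsection{Elliptic endoscopic data}
The dual group $\tilde G^\vee$ has character lattice $\bY^\sharp$, roots $n_\alpha\alpha^\vee$ and coroots $\alpha/n_\alpha$. By Proposition \ref{prop:K}, the connected components of $\cK$ are indexed by
\[
s=\xi|_{\bY^\sharp}\in\Hom(\bY^\sharp,\Q/\Z),
\]
that is, by the torsion points of the maximal torus of $\tilde G^\vee$. The component $\cK^s$ is a $T^\sharp$-torsor defined over $F$. Put
\[
\Phi^s=\{\alpha\in\Phi:s(n_\alpha\alpha^\vee)=0\},\qquad W_H=W(\Phi^s).
\]
Let $H$ be the pinned split group with maximal torus $T^\sharp$, roots $\alpha/n_\alpha$ and coroots $n_\alpha\alpha^\vee$, for $\alpha\in\Phi^s$. It is dual to the connected centralizer of $s$ in $\tilde G^\vee$. The stabilizer of $s$ in $W$ is $W_H\rtimes\Omega^s$, where $\Omega^s$ preserves the positive roots of $H$.

\begin{lemma}\label{lem:Z}
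We have $\Phi_p\subset\Phi^s$ for all $p\in\cK^s$. The subvariety $\cZ^s=\{p\in\cK^s:\Phi_p=\Phi^s\}$ is a torsor under the centre $Z_H$. For $z\in\cZ^s$ and $h\in T^\sharp$,
\[
\Phi_{hz}=\{\alpha\in\Phi^s:(\alpha/n_\alpha)(h)=1\}.
\]
\end{lemma}
\begin{proof}
The element $Q(\alpha^\vee)/m$ has order $n_\alpha$ in $\Q/\Z$. Fix $\xi$ above $s$ and apply Proposition \ref{prop:K}(ii). If $\alpha\notin\Phi^s$, then $\alpha$ never belongs to $\Phi_{[u,\xi]}$. If $\alpha\in\Phi^s$, then $\alpha\in\Phi_{[u,\xi]}$ exactly when $\alpha(u)$ lies in a certain residue class modulo $n_\alpha$. This proves everything except that $\cZ^s$ is non-empty.

The simple roots of $\Phi^s$ are linearly independent, so some $\Phi_p$ contains all of them. Then $W_H$ fixes $p$ and preserves $\Phi_p$. Hence $\Phi_p=\Phi^s$.
\end{proof}

\begin{definition}
An \emph{endoscopic datum} over $k$ is a pair $(s,\rho)$, where $\rho:\Gamma\to\Omega^s$ is a continuous homomorphism. Identifying $\Omega^s$ with $\mathrm{Stab}_W(s)/W_H$, we take data up to conjugation by $W$. We twist $H$ and $\cZ^s$ by $\rho$, keep the same names for the twists, and put
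\[
\bH=(H\times\cZ^s)/Z_H .
\]
The datum is also denoted by $\bH$. It is \emph{elliptic} if $Z_H^\circ$ is anisotropic. We write $\Out(\bH)$ for the centralizer of $\rho(\Gamma)$ in $\Omega^s$.
\end{definition}

The group $H$ is quasi-split and acts on $\bH$ by conjugation. Embed $Z_H$ into an induced torus $C$. By Hilbert's Theorem 90, $\cZ^s$ is a fibre of $C\to C/Z_H$. So $\bH$ is a coset of $H$ in the quasi-split group $H^+=(H\times C)/Z_H$. In the terminology of \cite{MW16}, it is a quasi-split twisted space with inner torsion.

If the datum is elliptic, then $s$ is fixed by a subgroup of $W$ with no non-zero invariants in $\bY$. Summing over this subgroup gives $|W|s=0$. So only finitely many $s$ occur in elliptic data.

\subsection{Correspondence of classes}
Over $\bar k$ we have $\cK^s=(T^\sharp\times\cZ^s)/Z_H\subset\bH$. Since $W_H$ fixes $\cZ^s$, its action on $\cK^s$ by conjugation in $\bH$ is the action considered above. Thus the geometric semisimple classes of $\bH$ are the $W_H$-orbits in $\cK^s$. By Lemma \ref{lem:Z}, the connected centralizer of $p$ in $H$ has roots $\alpha/n_\alpha$, $\alpha\in\Phi_p$.

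Let $\gamma\in\bH(k)$ be conjugate to $p\in\cK^s(\bar k)$, and let $t\in T(\bar k)$ be the image of $p$. The $W$-orbit of $p$ is $\Gamma$-stable, so the class $O_\gamma:=O_t$ is defined over $k$.

\begin{definition}
The element $\gamma$ is \emph{$G$-regular} if $\Phi_t=\emptyset$, and \emph{equi-singular} if $\Phi_p=\Phi_t$. In the equi-singular case we put $n_\gamma=\prod_{\alpha\in\Phi_t,\,\alpha>0}n_\alpha$.
\end{definition}

If $\gamma$ is equi-singular, the stabilizer of $p$ in $W$ is $W(\Phi_p)$. So the centralizer of $\gamma$ is connected, and the stable class of $\gamma$ is its geometric class. For $\delta\in O_\gamma(k)$, the groups $Z_{H_\gamma}^\circ$ and $Z_{G_\delta}^\circ$ are isogenous. We call $\gamma$, or $O_\gamma$, \emph{elliptic} if they are anisotropic. This forces $\bH$ to be elliptic.

\begin{lemma}\label{lem:bijection}
Let $(O,\bar b)$ be a pair as in Corollary \ref{cor:pairs}. There is exactly one datum $\bH$, up to conjugacy, such that an equi-singular element of $\bH(k)$ gives rise to this pair. The number of stable classes of such elements is $|\Out(\bH)|$.
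\end{lemma}
\begin{proof}
Let $p\in\cK^s$ be a point of the corresponding $W$-orbit. For $\sigma\in\Gamma$ there is a unique $w_\sigma\in W$ such that $w_\sigma\sigma(p)=p$ and $w_\sigma$ preserves the positive roots in $\Phi_p$. The map $w$ is a homomorphism to $W_H\rtimes\Omega^s$. Let $\rho$ be its projection to $\Omega^s$. Then $(s,\rho)$ is the only datum for which the $W_H$-orbit of $p$ is rational.

Every $W_H$-valued cocycle comes from a maximal torus of the quasi-split group $H$ \cite{Ra04}. So there is $h\in H(\bar k)$ such that $h^{-1}\sigma(h)$ represents $w_\sigma\rho(\sigma)^{-1}$, and then $hph^{-1}\in\bH(k)$.

Moving $p$ by $W$ conjugates $(s,\rho)$. The points of $Wp$ that give the same pair $(s,\rho)$ form one orbit under the inverse image of $\Out(\bH)$ in $W_H\rtimes\Omega^s$. The stabilizer of $p$ lies in $W_H$, so these points fall into $|\Out(\bH)|$ orbits of $W_H$.
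\end{proof}

\begin{example}\label{ex:Sp}
Let $G=\Sp(2n)$, and let $Q$ be a multiple of $\sum y_i^2$ by an integer prime to $m$.

If $m$ is even, then $\bY^\sharp=\frac m2\bY$ and $\tilde G^\vee=\Sp(2n,\C)$. All the $\Omega^s$ are trivial. The elliptic data are the ordered pairs $(n',n'')$ with $n'+n''=n$, and $\bH=H=\SO(2n'+1)\times\SO(2n''+1)$. By Proposition \ref{prop:K}(ii), the point $\cZ^s$ lies over $(1^{n'},(-1)^{n''})\in T$. So the correspondence of eigenvalues is
\[
(a_i',a_j'')\longmapsto\bigl((a_i')^{m/2},-(a_j'')^{m/2}\bigr).
\]
For $m=2$ this is the correspondence of \cite{Li11,Li15}.

If $m$ is odd, then $\bY^\sharp=m\bY$ and $\tilde G^\vee=\SO(2n+1,\C)$. An elliptic $s$ lifts to a unique $\xi$ with $2\xi=0$, and $[0,\xi]$ is a rational point of $\cZ^s$. So $\bH=H=\Sp(2n')\times\SO(2n'')$, with a quasi-split second factor other than the split $\SO(2)$. The eigenvalues are raised to the power $m$.
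\end{example}

\section{Transfer: the statements}\label{sec:statements}
\subsection{Transfer factors}
The variety $\fc$ is an affine space. Let $\st:\fc\to G$ be Steinberg's section \cite{St65}. It is defined over $\Z$ and takes its values in the regular elements, semisimple or not. Fix once and for all a lift $\lambda\in\cP_m(\fc,\st)$ over $F$.

For $a\in\fc(k)$, write the Jordan decomposition as $\st(a)=\exp(N_a)\delta_a$. The element $N_a$ is regular nilpotent in $\mathfrak g_{\delta_a}$, so $G_{\delta_a}$ is quasi-split. Define the lift $\tilde\delta_a$ of $\delta_a$ by
\[
\lambda(a)=\Exp(N_a)\,\tilde\delta_a .
\]

\begin{definition}\label{def:factor}
Let $\gamma\in\bH(k)$ be equi-singular, with image $a\in\fc(k)$. By Corollary \ref{cor:pairs} it determines an element of $\cP(\bar O_\gamma)^\Gamma$. Let $b_\gamma\in\cP(O_\gamma)$ be the unique lift with this geometric class such that $b_\gamma(\delta_a)=\tilde\delta_a$. For local $k$, and $\tilde\delta$ above $\delta\in O_\gamma(k)$, the \emph{transfer factor} $\Delta(\gamma,\tilde\delta)\in\mathbb S^1$ is defined by
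\[
\tilde\delta=\Delta(\gamma,\tilde\delta)\,b_\gamma(\delta).
\]
\end{definition}

The factor depends only on the stable class of $\gamma$, and it is genuine in $\tilde\delta$. By \eqref{eq:equivariance}, it is invariant under conjugation of $\tilde\delta$. The same formula shows that every $\delta\in O_\gamma(k)$ is \emph{good}: its lifts commute with $G_\delta(k)$. The construction commutes with the passage from $F$ to $F_v$. So \eqref{eq:adelic} gives the product formula $\prod_v\Delta_v(\gamma,\delta)=1$ for $\gamma\in\bH(F)$ and $\delta\in O_\gamma(F)$.

\begin{remark}\label{rem:normalization}
One may multiply the $\Delta_v$ by smooth, unitary, stably invariant functions on the $\bH(F_v)$, provided that these are trivial on integral points for almost all $v$ and satisfy the product formula. This changes $f^{\bH}$ but none of the theorems below. Character identities would require a particular choice of such functions. For instance, the factors of \cite{Li11} depend on an additive character, whereas ours do not. We do not discuss this choice.
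\end{remark}

\subsection{Orbital integrals and the local theorems}\label{sec:local-thms}
Fix a non-trivial character $\psi$ of $\A/F$ and a $W$-invariant positive definite form $\mathsf q$ on $\bY\otimes\Q$. The Lie algebra of a semisimple centralizer in $G$ or $H$ has, geometrically, the Cartan subalgebra $\ft$. So $\mathsf q$ extends uniquely to an invariant non-degenerate form on it. We give all these centralizers, tori included, the Haar measures that are self-dual for $\psi_v\circ\mathsf q$ on the Lie algebra.

These measures are compatible with inner twisting and with isogenies of tori. Their product over all $v$, with the usual convergence factors, is the Tamagawa measure. On the ambient groups $G(F_v)$ and $H(F_v)$ we take any measures whose product is the Tamagawa measure and which give volume $1$ to the integral points for almost all $v$.

Let $k=F_v$. For $\delta$ semisimple and good, put
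\[
J_{\tilde G}(\tilde\delta,f)=|D^G(\delta)|^{1/2}\int_{G(k)/G_\delta(k)}f(g\tilde\delta g^{-1})\,dg .
\]
For equi-singular $\gamma$ and $f'\in C_c^\infty(\bH(k))$, put
\begin{align*}
J^{\bH}(\gamma,f)&=\sum_{\delta\in O_\gamma(k)/\mathrm{conj}}\Delta(\gamma,\tilde\delta)\,e(G_\delta)\,J_{\tilde G}(\tilde\delta,f)
=|D^G(\delta_a)|^{1/2}\int_{O_\gamma(k)}e(G_x)f(b_\gamma(x))\,dx,\\
S_{\bH}(\gamma,f')&=|D^H(\gamma)|^{1/2}\int_{(H/H_\gamma)(k)}e(H_x)f'(x)\,dx .
\end{align*}
In the second line, $H/H_\gamma$ is identified with the class of $\gamma$.

\begin{theorem}[Transfer]\label{thm:transfer}
Let $v$ be any place. For every anti-genuine $f\in C_c^\infty(\tilde G_v)$ there is $f^{\bH}\in C_c^\infty(\bH(F_v))$ such that $J^{\bH}(\gamma,f)=S_{\bH}(\gamma,f^{\bH})$ for all $G$-regular $\gamma$.
\end{theorem}

Such a function $f^{\bH}$ is called a \emph{transfer} of $f$.

\begin{theorem}[Fundamental lemma]\label{thm:FL}
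There is a finite set of places, independent of the elliptic datum $\bH=(s,\rho)$ over $F$, outside which the following holds.
\begin{enumerate}
\item[(i)] If $\rho$ is ramified at $v$, then $0$ is a transfer of $f_{K_v}$.
\item[(ii)] If $\rho$ is unramified at $v$, and $K_v$ and $H(\fo_v)$ have volume $1$, then $\one_{\bH(\fo_v)}$ is a transfer of $f_{K_v}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Equi-singular transfer]\label{thm:equi}
If $f^{\bH}$ is a transfer of $f$, then for every equi-singular $\gamma\in\bH(F_v)$,
\[
J^{\bH}(\gamma,f)=|n_\gamma|_v\,S_{\bH}(\gamma,f^{\bH}).
\]
\end{theorem}

The factor $|n_\gamma|_v$ plays the role of the power of $|2|_v$ in \cite{Li15}, where other measures are used.

\section{Stabilization of the elliptic terms}\label{sec:stabilization}
In this section $k=F$. Let $f=\prod_vf_v$ be an anti-genuine test function on $\tilde G$, with $f_v=f_{K_v}$ for almost all $v$.

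\subsection{Pre-stabilization}
The elliptic part of the trace formula is
\[
T^{\tilde G}_{\mathrm{ell}}(f)=\sum_OT_O(f),\qquad T_O(f)=\int_{G(\A)/G(F)}\sum_{\delta\in O(F)}f(g\delta g^{-1})\,dg,
\]
where $O$ runs over the elliptic geometric semisimple classes defined over $F$. Only finitely many rational classes contribute \cite[Proposition 8.2]{Ko86}. Call $\delta\in O(F)$ \emph{good} if it commutes with $G_\delta(\A)$ in $\tilde G$. A good class contributes $\tau(G_\delta)$ times its adelic orbital integral, and any other class contributes $0$.

For an $F$-variety $V$, let $\Br_a(V)=\ker(\Br V\to\Br\bar V)/\Br F$. Let $\Br_0(V)\subset\Br_a(V)$ be the subgroup of classes that are trivial at every place. We use the following results of Sansuc \cite[Lemme 6.8, Th\'eor\`eme 8.5]{Sa81}; the restriction on $E_8$ made there is removed by the Hasse principle. Let $I$ be a connected reductive group and $E$ an $I$-torsor. The action $E\times I\to E$ induces an isomorphism $\Br_a(E)\simeq\Br_a(I)$. The Brauer--Manin obstruction of $E$ then defines a bijection
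\begin{equation}\label{eq:sansuc}
\ker^1(F,I)\xrightarrow{\ \sim\ }\Hom(\Br_0(I),\Q/\Z).
\end{equation}

Let $\delta\in O(F)$ and $I=G_\delta$, and choose $\tilde\delta\in\cP(F,\delta)$. Then $x\mapsto x\tilde\delta x^{-1}$ and $x\mapsto\tilde\delta$ are two lifts of the constant map $I\to\{\delta\}$. Their difference is a class $\omega\in H^2(I,\Lambda)$ that vanishes at $1$, and whose values are the commutators of $\delta$ with elements of $I$. Since $\mathrm{Pic}(I)$ is finite, $H^2(I,\Lambda)=\Br(I)$. The class $\omega$ vanishes on $\bar I$, by \eqref{eq:equivariance} applied to an element of $\cP(\bar O)$. So we can view it in $\Br_a(I)$.

\begin{lemma}\label{lem:omega}
If $\omega=0$, then $\cP(O)\neq\emptyset$. If $\delta$ is good, then $\omega\in\Br_0(I)$.
\end{lemma}
\begin{proof}
The pair $(c|_O,\tilde\delta)$ defines a class in the relative cohomology group $H^3(O,\delta;\Lambda)$. Pull it back by the orbit map $(G,I)\to(O,\delta)$. On $G$, the pull-back of $c|_O$ is the coboundary of $x\mapsto x\tilde\delta x^{-1}$. So the class we obtain in $H^3(G,I;\Lambda)$ is $\pm\partial\omega$.

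Over $\bar F$, the map $H^i(\bar O,\delta)\to H^i(\bar G,\bar I)$ is bijective for $i\leq2$. Indeed both groups vanish for $i\leq1$, and both are dual to $\pi_1(I)$ for $i=2$. For $i=3$ the map is injective, by \eqref{eq:topology}. Its cone is therefore concentrated in degrees $\geq3$. Hence $H^3(O,\delta)\to H^3(G,I)$ is injective, which proves the first assertion.

Let $I_1\to I$ be a $z$-extension, and let $D$ be the maximal torus quotient of $I_1$. The map $I_1\to I$ is locally trivial for the Zariski topology. Thus, over $F$ and over each $F_v$, we have
\[
\Br_a(I)\hookrightarrow\Br_a(I_1)=\Br_a(D)=H^2(\Gamma,X^*(D));
\]
see \cite[Lemme 6.9]{Sa81}. If $v$ is finite, then $I_1(F_v)\to D(F_v)$ is onto. By local duality for tori, a class in $H^2(F_v,X^*(D))$ that pairs trivially with $D(F_v)$ is zero. So if $\delta$ is good, $\omega$ vanishes at all finite places.

Finally, view $\omega$ in $H^1(F,X^*(D)\otimes\Q/\Z)$. It is inflated from a finite Galois group. By Chebotarev's theorem it vanishes on every cyclic subgroup of that group, and hence at the real places.
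\end{proof}

\begin{theorem}\label{thm:prestab}
For every elliptic class $O$,
\[
T_O(f)=\sum_{\bar b\in\cP(\bar O)^\Gamma}\ \int_{O(\A)}e(G_x)f(b(x))\,dx,
\]
where $b\in\cP(O)$ is any lift with geometric class $\bar b$.
\end{theorem}
\begin{proof}
The set $O(F)$ contains one of the points $\delta_a$. By Lemma \ref{lem:lift}, each $\bar b$ comes from a lift $b$, unique up to $\Br F$. So the map $b:O(\A)\to\tilde G$ depends only on $\bar b$.

Suppose first that a lift $b$ exists. Put $\phi=f\circ b\in C_c^\infty(O(\A))$. By \eqref{eq:adelic} and \eqref{eq:equivariance}, we have $f(g\delta g^{-1})=\phi(g\cdot\delta)$ for $\delta\in O(F)$ and $g\in G(\A)$. Fix $\delta$ and let $I=G_\delta$. Since $G$ is simply connected, the pre-stabilization formula of \cite[\S9]{Ko86} and \cite[Th\'eor\`eme 3.9]{Lab01} reads
\[
T_O(f)=\sum_{\kappa\in Z(\hat I)^\Gamma}\int_{O(\A)}e(G_x)\,\langle\inv(x),\kappa\rangle\,\phi(x)\,dx .
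\]
The group $Z(\hat I)^\Gamma$ is finite, and equals $H^2(\bar O,\Lambda)^\Gamma$ by \eqref{eq:topology}. View $\kappa$ as a class in $H^2(O,\Lambda)$ vanishing at $\delta$.

We claim that the value of this class at $x\in O(F_v)$ is $\langle\inv(x),\kappa\rangle$, up to a universal inversion. Let $R$ be a fundamental torus of $I_{F_v}$. Then $x$ comes from $(G/R)(F_v)$, by \cite[Lemma 10.2]{Ko86}. The pull-back of $\kappa$ to $G/R$ is $\langle G\to G/R,\kappa\rangle$, by Lemma \ref{lem:lift}. This proves the claim. The sum over $\kappa$ is therefore a sum over the lifts $b+\kappa$, as required.

Suppose now that no lift exists. We must show that $T_O(f)=0$. Let $\delta\in O(F)$ be good. By Lemma \ref{lem:omega}, $\omega$ is a non-zero element of $\Br_0(I)$. Consider the rational classes $\delta'$ that are conjugate to $\delta$ under $G(\A)$. Since $\ker^1(F,G)=1$, they are parametrized by $\ker^1(F,I)$, through the torsors $E=\{x:x\delta x^{-1}=\delta'\}$.

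On $E$, the difference between $x\mapsto x\tilde\delta x^{-1}$ and a constant lift of $\delta'$ is an algebraic Brauer class $\omega_E$. It satisfies $\omega_E(xi)=\omega_E(x)+\omega(i)$, so it corresponds to $\omega$ under $\Br_a(E)\simeq\Br_a(I)$. For $x\in E(\A)$ we thus have, in $\tilde G$,
\[
x\delta x^{-1}=\chi(E)\,\delta',
\]
where $\chi(E)$ is the Brauer--Manin pairing of $E$ with $\omega$. Inner forms have equal Tamagawa numbers \cite{Ko88}. So the term of $\delta'$ is $\chi(E)$ times the term of $\delta$. By \eqref{eq:sansuc}, $\sum_E\chi(E)=0$.
\end{proof}

\subsection{Application of the transfer}
For each elliptic datum $\bH$, choose local transfers $f_v^{\bH}$. Take those of Theorem \ref{thm:FL} wherever it applies, and put $f^{\bH}=\prod_vf_v^{\bH}$. There are finitely many $s$, and finitely many $\rho$ unramified outside a given finite set. So $f^{\bH}=0$ for almost all $\bH$. Define
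\[
ST^{\bH}_{\mathrm{equi,ell}}(f^{\bH})=\tau(H)\sum_\gamma\int_{(H/H_\gamma)(\A)}e(H_x)f^{\bH}(x)\,dx,
\]
where $\gamma$ runs over the elliptic equi-singular stable classes of $\bH(F)$ and the measures are Tamagawa measures.

\begin{theorem}\label{thm:main}
Let $G$ be split, semisimple and simply connected over a number field $F\supset\mu_m$, and let $\tilde G$ be any Brylinski--Deligne cover of $G(\A)$ of degree $m$. Then
\[
T^{\tilde G}_{\mathrm{ell}}(f)=\sum_{\bH\ \mathrm{elliptic}}\iota(\tilde G,\bH)\,ST^{\bH}_{\mathrm{equi,ell}}(f^{\bH}),\qquad\iota(\tilde G,\bH)=\frac1{\tau(H)\,|\Out(\bH)|}.
\]
\end{theorem}
\begin{proof}
By Theorem \ref{thm:prestab} and Lemma \ref{lem:bijection},
\[
T^{\tilde G}_{\mathrm{ell}}(f)=\sum_{\bH}|\Out(\bH)|^{-1}\sum_\gamma\int_{O_\gamma(\A)}e(G_x)f(b_\gamma(x))\,dx .
\]
Fix $\gamma$. The Weyl discriminants satisfy the product formula. So the integral is the Euler product of the $J^{\bH}(\gamma,f_v)$, with the convergence factors of $G_{\delta_a}$. Likewise the stable integral of $f^{\bH}$ is the Euler product of the $S_{\bH}(\gamma,f_v^{\bH})$, with the convergence factors of $H_\gamma$. The two families of convergence factors agree, because the connected centres are isogenous. Theorem \ref{thm:equi} and the equality $\prod_v|n_\gamma|_v=1$ show that the two products are equal.
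\end{proof}

\section{Descent and the proof of the transfer}\label{sec:descent}
From now on $k$ is a completion of $F$.

\subsection{Review of the Lie algebra case}\label{sec:review}
Let $L$ be a connected reductive $k$-group and $\phi\in C_c^\infty(\fl(k))$. We write $S_{\fl}(X,\phi)$ for the stable orbital integral multiplied by $|D^{\fl}(X)|^{1/2}$. Let $M$ be an endoscopic group of $L$, and let $\Delta$ be a Langlands--Shelstad factor for the Lie algebras, without the term $\Delta_{IV}$ \cite{LS87}. Put
\[
J^M(Y,\phi)=\int_{X\leftrightarrow Y}|D^{\fl}(X)|^{1/2}\Delta(Y,X)\phi(X)\,dX .
\]
Two quasi-split groups $L,L'$ form a \emph{non-standard pair} if their rational cocharacter spaces are identified, compatibly with $\Gamma$, so that the roots $\alpha$ and coroots $\alpha^\vee$ of $L$ correspond to the roots $\alpha/n_\alpha$ and coroots $n_\alpha\alpha^\vee$ of $L'$. Their Lie algebras then have the same regular stable classes. Measures on corresponding tori are matched through their Lie algebras. We use the following known results.

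\begin{itemize}
\item[(A)] \emph{Transfer} \cite{Sh82,Wa97,Ngo10}. There is $\phi^M$ such that $J^M(Y,\phi)=S_{\mathfrak m}(Y,\phi^M)$. If $M$ is the quasi-split inner form of $L$, the measures are compatible and $\Delta=1$, then $\phi^M(0)=e(L)\phi(0)$; see \cite[\S3]{Ko88} and \cite[\S2.4]{LS90}.

\item[(B)] \emph{The Kostant slice} \cite{Ko99}. If $L$ is quasi-split, $\Delta(Y,X)$ is constant when $X$ is restricted to the Kostant slice through a given rational regular nilpotent element.

\item[(C)] \emph{Non-standard transfer.} For a non-standard pair, the functions $S_{\fl}(\cdot,\phi)$ and $S_{\fl'}(\cdot,\phi')$ fill the same space. For $p$-adic $k$ this is \cite[\S1.8]{Wa08} together with \cite{Ngo10}. For archimedean $k$ it follows from the description of this space in \cite[\S6]{Bo94}. That description consists of Weyl invariance, support and smoothness conditions, and jump relations in semisimple rank one. None of these changes when the roots are multiplied by positive numbers.

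\item[(D)] \emph{Fundamental lemmas} \cite[Th\'eor\`emes 1 and 2]{Ngo10}, transferred to characteristic zero in \cite{Wa06,CHL11}. Let the residual characteristic be large and $L$ unramified. Give the integral points of unramified groups volume $1$, and normalize $\Delta$ to be $1$ on an integral Kostant slice. If $M$ is unramified, then $J^M(Y,\one_{\fl(\fo)})=S_{\mathfrak m}(Y,\one_{\mathfrak m(\fo)})$. For a non-standard pair, $S_{\fl}(\cdot,\one_{\fl(\fo)})=S_{\fl'}(\cdot,\one_{\fl'(\fo)})$. If $M$ is ramified, then $J^M(Y,\one_{\fl(\fo)})=0$, because $L_{\mathrm{ad}}(\fo)$ acts on $\Delta$ through a non-trivial character; see \cite[Proposition 7.5]{Ko86}.

\item[(E)] \emph{Local nature of stable orbital integrals} \cite[\S2.2]{LS90}, \cite[I.4.8]{MW16}. Let $\Psi$ be a stably invariant function on the $G$-regular elements of $\bH(k)$, with support bounded modulo conjugation. Suppose that for each semisimple $\gamma_0$ with $H_{\gamma_0}$ quasi-split, the function $Y\mapsto\Psi(\exp(Y)\gamma_0)$ agrees near $0$ with some $S_{\mathfrak h_{\gamma_0}}(Y,\phi)$. Then $\Psi=S_{\bH}(\cdot,f')$ for some $f'\in C_c^\infty(\bH(k))$.
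\end{itemize}

\subsection{Descent of the transfer factor}
Consider a point $p\in\cK(\bar k)$ above $t$, an element $\uY\in\ft(\bar k)$, and a homomorphism $w:\Gamma\to W$, such that
\begin{equation}\label{eq:triple}
w_\sigma\sigma(p)=p,\qquad w_\sigma\sigma(\uY)=\uY\qquad(\sigma\in\Gamma).
\end{equation}
Assume that $\exp(\uY/m)$ converges in $T^\sharp$ and that $\alpha(\uY)\neq0$ for all $\alpha\in\Phi_t$. We say that a rational pair $(\delta,X)$ \emph{matches} if it is conjugate to $(t,\uY)$ under $G(\bar k)$.

Let $(\delta_0,X_0)$ be a matching pair. Put $I=G_{\delta_0}$, and let $R$ be the centralizer of $X_0$ in $I$. It is a maximal torus, and its cocycle is $w$. Write $R_{\mathrm{sc}}$ for its inverse image in $I_{\mathrm{sc}}$.

The $w_\sigma$ preserve $\Phi_t$ and $\kappa_p$. Modulo $W(\Phi_t)$, they give the Galois action on the root datum of $I$. So $(\kappa_p,w)$ is an ordinary endoscopic datum for
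\[
I^\natural=I_{\mathrm{sc}}\times Z_I^\circ,
\]
a group with the same Lie algebra $\ffi$ as $I$. Its endoscopic group $M$ has root system $\Phi_p$. The datum $(-\kappa_p,w)$ has the same group $M$. Results (A)--(D) hold for both data, so we need not keep track of the sign of $\kappa_p$.

\begin{lemma}\label{lem:deform}
Fix a lift $\tilde\delta_0\in\cP(k,\delta_0)$. Let $b_R$ be the lift of $G/R\to G$, $x\mapsto x\delta_0x^{-1}$, with geometric class $p$ and $b_R(1)=\tilde\delta_0$.
\begin{enumerate}
\item[(i)] The map $x\mapsto x\exp(X_0)\delta_0x^{-1}$ has a lift with geometric class $\exp(\uY)p$, whose values on $(G/R)(k)$ are $\Exp(xX_0x^{-1})\,b_R(x)$.
\item[(ii)] For $x\in(I/R)(k)$ we have $b_R(x)=\langle\inv(x),\kappa_p\rangle\,\tilde\delta_0$, where $\inv(x)\in H^1(k,R_{\mathrm{sc}})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The analogue of $\cK$ with coefficients in $\mu_m$ is a $\hat T[m]$-torsor over $T$. It embeds in $\cK$ as an open and closed subscheme containing the identity, so it contains $T^\sharp$. The point $\exp(\uY/m)\in T^\sharp$ is fixed by the $w_\sigma\sigma$. By Lemma \ref{lem:lift}, it is the geometric class of some
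\[
b_1\in\cP_m(G/R,\ x\mapsto x\exp(X_0/m)x^{-1}).
\]
Then $b_1^m\,b_R$ has class $\exp(\uY)p$, and $b_1(x)^m=\Exp(xX_0x^{-1})$ by the definition of $\Exp$. This proves (i).

On $I/R=I_{\mathrm{sc}}/R_{\mathrm{sc}}$, the difference $b_R-\tilde\delta_0$ is a class in $H^2$. It vanishes at $1$ and has geometric class $\kappa_p$. By Lemma \ref{lem:lift} it equals $\langle I_{\mathrm{sc}}\to I/R,\kappa_p\rangle$. This proves (ii).
\end{proof}

Now let $\gamma_0\in\bH(k)$ be semisimple, with $I'=H_{\gamma_0}$ quasi-split. Write $\gamma_0=h_0ph_0^{-1}$ with $p\in\cK^s(\bar k)$, and let $t\in T(\bar k)$ and $a\in\fc(k)$ be the images of $p$. Take $\delta_0=\delta_a$ and $\tilde\delta_0=\tilde\delta_a$. Let $\delta_0,\delta_1,\dots$ represent the conjugacy classes in $O_t(k)$, with centralizers $I_j$ and lifts $\tilde\delta_j$.

Let $Y\in\ffi'(k)$ be near $0$, with $\exp(Y)\gamma_0$ $G$-regular. Here and below, ``near $0$'' refers to the image in the adjoint quotient. Choose $h\in I'(\bar k)h_0$ such that $\uY=h^{-1}Yh$ lies in $\ft$, and put $w_\sigma=h^{-1}\sigma(h)\rho(\sigma)\in W$. Then \eqref{eq:triple} holds, and $w$ is independent of $Y$ modulo $W(\Phi_p)$. We obtain an endoscopic group $M$ of all the $I_j^\natural$. By Lemma \ref{lem:Z}, $(M,I')$ is a non-standard pair. We use it to identify the regular stable classes of $\mathfrak m$ and $\ffi'$. Then $X\in\ffi_j(k)$ corresponds to $Y$ exactly when $(\delta_j,X)$ matches.

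\begin{proposition}\label{prop:descent}
For $Y$ near $0$ and $X\in\ffi_j(k)$ corresponding to $Y$, the function
\[
\Delta_j(Y,X)=\Delta\bigl(\exp(Y)\gamma_0,\ \Exp(X)\tilde\delta_j\bigr)
\]
is a Langlands--Shelstad transfer factor for $M$ and $I_j^\natural$. If $\gamma_0$ is equi-singular, then $\Delta_j(Y,X)=\Delta(\gamma_0,\tilde\delta_j)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the base point.} Let $\mathcal S\subset\ffi$ be the Kostant slice through $N_a$. The map
\[
G\times\mathcal S\to G,\qquad(g,X)\mapsto g\exp(X)\delta_0g^{-1}
\]
is a submersion at $(1,N_a)$, and sends this point to $\st(a)$. So for $a'$ near $a$ we can write $\st(a')=g\exp(X_0)\delta_0g^{-1}$, with $(g,X_0)$ depending continuously on $a'$ and equal to $(1,N_a)$ at $a'=a$. Two continuous lifts to the $m$-fold cover that agree at $a$ agree near $a$. Therefore
\[
\lambda(a')=g\Exp(X_0)\tilde\delta_0g^{-1}.
\]
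Take for $a'$ the image of $\gamma=\exp(Y)\gamma_0$. The map from the adjoint quotient of $\ffi$ to $\fc$ is injective near $0$, because the stabilizer of $t$ is $W(\Phi_t)$. So $X_0$ is the point of $\mathcal S$ that corresponds to $Y$.

The lift $b_\gamma$ and the lift of Lemma \ref{lem:deform}(i) have the same geometric class. By \eqref{eq:equivariance} and the last formula, they have the same value at $\st(a')$. Hence they are equal. For each $X$ corresponding to $Y$, there is a unique $x\in(G/R)(k)$ that conjugates $(\delta_0,X_0)$ to $(\delta_j,X)$, and we obtain
\begin{equation}\label{eq:Delta-j}
\tilde\delta_j=\Delta_j(Y,X)\,b_R(x).
\end{equation}
If $\gamma_0$ is equi-singular, then $b_R$ is the pull-back of $b_{\gamma_0}$, by Lemma \ref{lem:lift}. This proves the last assertion.

\emph{Step 2: two tori.} Take two pairs $(Y_1,X_1)$ and $(Y_2,X_2)$ for the same $j$. Let $R_1,R_2\subset I$ and $x_1,x_2$ be attached to them as in Step 1. Then $(x_1,x_2)$ is a $k$-point of
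\[
V=G/R_1\times_{G/I}G/R_2 .
\]
On $V$, the pull-backs of $b_{R_1}$ and $b_{R_2}$ lift the same morphism. Their difference is a class $d=b_{R_2}-b_{R_1}\in H^2(V,\Lambda)$, which vanishes at $(1,1)$. By \eqref{eq:Delta-j},
\[
\Delta_j(Y_1,X_1)/\Delta_j(Y_2,X_2)=d(x_1,x_2).
\]

Let us recall the Langlands--Shelstad ratio \cite[\S\S3.4, 3.7]{LS87}. Use the admissible embeddings that send $Y_1$ and $Y_2$ into $\mathcal S$. By (B), the terms $\Delta_I\Delta_{II}$ cancel, and only the cohomological term $\Delta_{III_1}$ remains. To describe it, let $Z$ be the centre of $I_{\mathrm{sc}}$, embedded diagonally, and put
\[
L=(I_{\mathrm{sc}}\times I_{\mathrm{sc}})/Z,\qquad U=(R_{1,\mathrm{sc}}\times R_{2,\mathrm{sc}})/Z .
\]
The lattice $X_*(U)$ consists of the pairs $(y_1,y_2)$ of coweights of $\Phi_t$ with $y_2-y_1\in\Z\Phi_t^\vee$. It carries the $\Gamma$-invariant character $\kappa_U(y_1,y_2)=\kappa_p(y_2-y_1)$.

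The diagonal map $I\to I_{\mathrm{ad}}\to L$ gives an $L$-torsor $\mathcal T=G\times^IL$ over $G/I$. We have $\mathcal T/U=V$, so $\mathcal T$ is a $U$-torsor over $V$. Choose $y\in G(\bar k)$ with $y\delta_0y^{-1}=\delta_j$, and write $x_i=yg_i^{-1}R_i$ with $g_i\in I_{\mathrm{sc}}(\bar k)$. Let $u(\sigma)\in I_{\mathrm{sc}}(\bar k)$ have the same image in $I_{\mathrm{ad}}$ as $y^{-1}\sigma(y)$. The fibre of $\mathcal T$ at $(x_1,x_2)$ has the cocycle
\[
\sigma\mapsto\bigl(g_1u(\sigma)\sigma(g_1)^{-1},\ g_2u(\sigma)\sigma(g_2)^{-1}\bigr).
\]
After inverting the first coordinate of $U$, this cocycle and $\kappa_U$ are those of \cite[\S3.4]{LS87}. So, up to the sign of $\kappa_p$, the Langlands--Shelstad ratio is the value of $\langle\mathcal T,\kappa_U\rangle$ at $(x_1,x_2)$.

It remains to show that $d=\langle\mathcal T,\kappa_U\rangle$. Both classes vanish at $(1,1)$. Over $\bar k$ we have $V\simeq G/T\times_{G/G_t}G/T$, and both $b_{R_i}$ become $p$. This variety is a fibration over $G/T$ with fibre $G_t/T$, and the diagonal is a section. So it is simply connected, and its $H_2$ is generated by those of the diagonal and of the fibre. On the diagonal, both classes vanish. On the fibre $\{1\}\times G_t/T$, both are equal to $\kappa_p$. By Lemma \ref{lem:lift} the two classes coincide.
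\end{proof}

\subsection{Proof of the transfer}
\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Keep the notation above, and restrict $X\in\ffi_j(k)$ to a small invariant neighbourhood of $0$. By Harish-Chandra's compactness lemma, the $g\in G(k)$ such that $f(g\Exp(X)\tilde\delta_jg^{-1})\neq0$ for some such $X$ lie in a set that is compact modulo $I_j(k)$. Choose $\beta_j\in C_c^\infty(G(k))$ with $\int_{I_j(k)}\beta_j(gi)\,di=1$ on this set. Put
\[
\phi_j(X)=\left|\frac{D^G(\exp(X)\delta_j)}{D^{\ffi_j}(X)}\right|^{1/2}\int_{G(k)}\beta_j(g)\,f(g\Exp(X)\tilde\delta_jg^{-1})\,dg .
\]
The first factor extends to a smooth invariant function near $0$. After multiplying by an invariant cut-off function, we have $\phi_j\in C_c^\infty(\ffi_j(k))$.

Let $\gamma=\exp(Y)\gamma_0$. Integrate $f\circ b_\gamma$ along the equivariant map $O_\gamma=G/R\to G/I=O_t$. Its fibre over $\delta_j$ consists of the $\exp(X)\delta_j$ with $X\leftrightarrow Y$. Using \eqref{eq:equivariance}, we get
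\begin{equation}\label{eq:descent}
J^{\bH}(\exp(Y)\gamma_0,f)=\sum_j\int_{X\leftrightarrow Y}|D^{\ffi_j}(X)|^{1/2}\,\Delta_j(Y,X)\,\phi_j(X)\,dX .
\end{equation}
This step does not require $\delta_j$ to be good. By Proposition \ref{prop:descent} and (A), the right-hand side is a stable orbital integral on $\mathfrak m$. By (C), it is a stable orbital integral on $\ffi'$.

The function $J^{\bH}(\cdot,f)$ is stably invariant. Its support is bounded modulo conjugation, since $\cK^s/W_H\to\fc$ is finite. Now (E) gives the theorem.
\end{proof}

\section{The fundamental lemma}
\begin{proof}[Proof of Theorem \ref{thm:FL}]
We exclude finitely many places, so that the following hold for $k=F_v$, with ring of integers $\fo$ and $K=G(\fo)$.
\begin{itemize}
\item The data $c$, $\eta$ and $\lambda$ extend over $\fo$.
\item The residual characteristic $\ell$ does not divide $m|W|$.
\item The prime $\ell$ is large enough for (D), and for $\exp$ to be a bijection between topologically nilpotent and topologically unipotent elements.
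\end{itemize}
Only finitely many root data are involved, so these conditions do not depend on $\bH$. We have $\cK^s=T^\sharp\cdot[0,\xi]$, with $\xi$ of order dividing $m|W|$. This gives integral models of $\cK^s$ and $\cZ^s$, and of $\bH$ if $\rho$ is unramified.

Let $\gamma\in\bH(k)$ be $G$-regular, conjugate to $p_\gamma\in\cK^s(\bar k)$, with image $a\in\fc(k)$. If $a$ is not integral, both sides vanish. Otherwise $p_\gamma$ is integral, and it has a topological Jordan decomposition
\[
p_\gamma=\exp(\uY)\,p,
\]
with $p$ of finite order prime to $\ell$ and $\uY$ topologically nilpotent. Let $w_\sigma\in W_H\rho(\sigma)$ be defined by $w_\sigma\sigma(p_\gamma)=p_\gamma$. By uniqueness of the decomposition, \eqref{eq:triple} holds.

\emph{The side of $G$.} Let $\st(a)=\exp(X_0)\delta_0$ be the topological Jordan decomposition in $K$. The pair $(\delta_0,X_0)$ matches, and $I=G_{\delta_0}$ is reductive over $\fo$. Let $\tilde\delta_0\in K$ be the integral lift. Since $\lambda(a)$ is integral too, $\lambda(a)=\Exp(X_0)\tilde\delta_0$. So $b_\gamma$ is the lift of Lemma \ref{lem:deform}(i).

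Suppose that $x\in(G/R)(k)$ conjugates $\st(a)$ into $K$. Then $x\delta_0x^{-1}\in K$. By \cite[Proposition 7.1]{Ko86}, this element is conjugate to $\delta_0$ under $K$. Hence $x\in K\cdot(I/R)(k)$. Give $I(\fo)$ volume $1$. Lemma \ref{lem:deform}(ii) yields
\[
J^{\bH}(\gamma,f_K)=|D^{\ffi}(X_0)|^{1/2}\int_{(I/R)(k)}\langle\inv(x),\kappa_p\rangle^{-1}\,\one_{\ffi(\fo)}(xX_0x^{-1})\,dx .
\]
The reduction of $\st(a)$ is regular, so the reduction of $X_0$ is regular nilpotent. Regular centralizers in $I_{\mathrm{ad}}$ are smooth with connected fibres. By Lang's theorem, $X_0$ is therefore conjugate under $I_{\mathrm{ad}}(\fo)$ to a point of an integral Kostant slice. The group $I_{\mathrm{ad}}(\fo)$ preserves $\ffi(\fo)$. So the right-hand side is the integral $J^M(\uY,\one_{\ffi(\fo)})$ of (D). Passing from $I$ to $I^\natural$ does not change the measure, since isogenous groups over a finite field have the same order.

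\emph{The ramified case.} Suppose that $w_\sigma\notin W(\Phi_p)$ for some $\sigma$ in the inertia group. This is automatic if $\rho$ is ramified. Then $M$ is ramified, and $J^{\bH}(\gamma,f_K)=0$ by (D). This proves (i).

If $\rho$ is unramified, the stable class of $\gamma$ does not meet $\bH(\fo)$ in this case. Indeed, the topologically semisimple part of an element of $\bH(\fo)$ has an unramified connected centralizer, while the Galois action on the root datum of that centralizer is given by $w$ modulo $W(\Phi_p)$. So both sides of (ii) vanish.

\emph{The unramified case.} Suppose that $w$ maps the inertia group into $W(\Phi_p)$. Modify each $w_\sigma$ by an element of $W(\Phi_p)$, so that it preserves the positive roots in $\Phi_p$. The resulting cocycle is unramified. By Lang's theorem it comes from a maximal torus of $H$ over $\fo$. Thus $p$ is conjugate to some $\gamma_0\in\bH(\fo)$, and $I'=H_{\gamma_0}$ is reductive over $\fo$. Replacing $\gamma$ by a stable conjugate, we may assume that $\gamma=\exp(Y)\gamma_0$, where $Y\in\ffi'(k)$ corresponds to $\uY$.

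We claim that if $x\in(H/I')(k)$ and $x\gamma_0x^{-1}\in\bH(\fo)$, then $x\in H(\fo)/I'(\fo)$. To see this, choose $H^+$ unramified, take an unramified $z$-extension $H_1$ of $H^+$, and lift $\gamma_0$ to $\gamma_1\in H_1(\fo)$. The element $x\gamma_1x^{-1}\in H_1(k)$ is bounded and has integral image in $H^+$, so it lies in $H_1(\fo)$. Centralizers of semisimple elements in $H_1$ are connected. So \cite[Proposition 7.1]{Ko86} gives $x\in(H/I')(\fo)$, which equals $H(\fo)/I'(\fo)$ by Lang's theorem.

The claim gives $S_{\bH}(\gamma,\one_{\bH(\fo)})=S_{\ffi'}(Y,\one_{\ffi'(\fo)})$. The two fundamental lemmas in (D) now yield
\[
J^{\bH}(\gamma,f_K)=S_{\mathfrak m}(Y,\one_{\mathfrak m(\fo)})=S_{\ffi'}(Y,\one_{\ffi'(\fo)})=S_{\bH}(\gamma,\one_{\bH(\fo)}).\qedhere
\]
\end{proof}

\section{Equi-singular transfer}\label{sec:equi}
\subsection{Values at the origin}
The next proposition extends to all root systems the comparison between types $B$ and $C$ in \cite[\S\S6--8]{Li15}. Self-dual measures remove the constants.

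\begin{proposition}\label{prop:origin}
Let $(L,L')$ be a non-standard pair. Give the groups and their tori the self-dual measures attached to $\mathsf q$. If
\begin{equation}\label{eq:push}
|D^{\fl}|^{1/2}S_{\fl}(\cdot,\phi)=|D^{\fl'}|^{1/2}S_{\fl'}(\cdot,\phi')
\end{equation}
near $0$, then $\phi(0)=\phi'(0)$.
\end{proposition}
\begin{proof}
By the Weyl integration formula, \eqref{eq:push} says that $\phi\,dX$ and $\phi'\,dX'$ have the same direct image on the common adjoint quotient.

A non-zero multiple of $\phi(0)$ can be read off from $S_{\fl}(\cdot,\phi)$ on a fundamental Cartan subalgebra; see \cite[\S2.4]{LS90}. For archimedean $k$ one uses Harish-Chandra's limit formula \cite{HC75}, which is valid for Schwartz functions. For $p$-adic $k$ one takes the homogeneous component of degree $0$ of the unnormalized integral \cite{Ro81}. Rescaling the roots changes these procedures only by a scalar. So there is a constant $C$ such that \eqref{eq:push} implies $\phi(0)=C\phi'(0)$.

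The constant can be computed from a single pair with $\phi(0)\neq0$. It is therefore multiplicative in products and unchanged by restriction of scalars, and it equals $1$ for abelian Lie algebras. So we may assume that $L$ and $L'$ are absolutely simple and simply connected.

If all the $n_\alpha$ are equal, then $\fl'$ is $\fl$ with its bracket rescaled. The form $\mathsf q$ and the map to the adjoint quotient are the same for both. We can take $\phi'=\phi$, and $C=1$. Otherwise there are two root lengths. Then $L$ and $L'$ are split of type $B$, $C$, $F_4$ or $G_2$, with the same Weyl group and the same rank $r$.

\emph{The real case.} Both groups have compact inner forms. On the Lie algebras of these forms, take the Gaussian $e^{\mathsf q(X,X)}$. The two direct images are proportional, since the orbital integrals are constant multiples of the same Gaussian. They also have the same total mass, so they are equal. Cut the Gaussians off by an invariant function, and transfer them to $\fl$ and $\fl'$ by (A). We obtain a pair satisfying \eqref{eq:push}. The values at $0$ are the Kottwitz signs of the compact forms, both equal to $(-1)^{(\dim L+r)/4}$. So $C=1$.

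\emph{The complex case.} Take the Gaussians $e^{-\|X\|^2}$, for the hermitian norms defined by $\mathsf q$ and the compact forms. For a function $\phi$ invariant under the compact form, and $X\in\ft$, the integral $S_{\fl}(X,\phi)$ is a constant multiple of $\int_{\mathfrak n}\phi(X+N)\,dN$. So the two direct images are again proportional and of the same total mass. Hence $C=1$.

\emph{The non-archimedean case.} Let $SO(X,\phi)$ be the unnormalized stable orbital integral for the following measures. On $L$ take the measure given by a Chevalley basis. On a maximal torus $R$ take the measure given by a generator of $\bigwedge^rX^*(R)$. For Chevalley root vectors, $\mathsf q(e_\alpha,e_{-\alpha})=\mathsf q(\alpha^\vee,\alpha^\vee)/2$. So, up to a factor depending only on $\psi_v$ and the number of roots, the left-hand side of \eqref{eq:push} is
\[
\prod_{\alpha>0}\bigl|\alpha(X)^2\,\mathsf q(\alpha^\vee,\alpha^\vee)/2\bigr|\cdot SO(X,\phi).
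\]
The product does not change under $(\alpha,\alpha^\vee)\mapsto(\alpha/n_\alpha,n_\alpha\alpha^\vee)$. Thus \eqref{eq:push} means that $SO(\cdot,\phi)=SO(\cdot,\phi')$ near $0$.

On an anisotropic torus $R$, Rogawski's formula \cite{Ro81} gives the component of degree $0$ of $SO(\cdot,\phi)$ as
\[
(-1)^r\,\frac{|H^1(k,R)|}{d_L\,\vol R(k)}\,\phi(0),
\]
where $d_L$ is the formal degree of the Steinberg representation. The number $d_L^{-1}$ is the volume of an Iwahori subgroup times the Poincar\'e series of the affine Weyl group, evaluated at the inverse of the residual cardinality. By Bott's formula it depends only on the exponents. So $d_L=d_{L'}$.

It remains to see that $|H^1(k,R)|/\vol R(k)$ is an isogeny invariant. Let $R\to R'$ be an isogeny with kernel $Z$, and write $h^i=|H^i(k,\cdot)|$. The isogeny multiplies our measures locally by $|\#Z|_k$. Since $H^2(k,R)=0$, the long exact sequence gives
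\[
\frac{\vol R'(k)}{\vol R(k)}=|\#Z|_k\,\frac{h^1(Z)}{h^0(Z)\,h^2(Z)}\cdot\frac{h^1(R')}{h^1(R)}=\frac{h^1(R')}{h^1(R)} .
\]
The last equality is Tate's local Euler characteristic formula. So $C=1$.
\end{proof}

\subsection{Proof of the equi-singular transfer}
\begin{proof}[Proof of Theorem \ref{thm:equi}]
Let $\gamma_0$ be equi-singular. Both sides depend only on its stable class, so we may assume that $I'=H_{\gamma_0}$ is quasi-split. We have $\kappa_p=0$, so $M=I^\natural$ and $(I,I')$ is a non-standard pair.

Choose $\tilde\delta_j=b_{\gamma_0}(\delta_j)$. By Proposition \ref{prop:descent}, all the $\Delta_j$ are equal to $1$. The $\delta_j$ are good, so $\phi_j(0)=J_{\tilde G}(\tilde\delta_j,f)$. Transfer each $\phi_j$ to the quasi-split form $\ffi$ by (A), and add the results. By \eqref{eq:descent}, we obtain a function $\phi$ such that, for $Y$ near $0$,
\[
J^{\bH}(\exp(Y)\gamma_0,f)=S_{\ffi}(Y,\phi),\qquad\phi(0)=\sum_je(I_j)\phi_j(0)=J^{\bH}(\gamma_0,f).
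\]
The centralizer of $\gamma_0$ is connected, so the same descent applies to $f^{\bH}$. It gives a function $\phi'$ on $\ffi'$ such that
\[
S_{\bH}(\exp(Y)\gamma_0,f^{\bH})=S_{\ffi'}(Y,\phi'),\qquad\phi'(0)=S_{\bH}(\gamma_0,f^{\bH}).
\]
Since $f^{\bH}$ is a transfer of $f$, we have $S_{\ffi}(\cdot,\phi)=S_{\ffi'}(\cdot,\phi')$ near $0$. Moreover $|D^{\ffi}|^{1/2}=|n_{\gamma_0}|\,|D^{\ffi'}|^{1/2}$. So the pair $(\phi,|n_{\gamma_0}|\phi')$ satisfies \eqref{eq:push}, and Proposition \ref{prop:origin} gives $\phi(0)=|n_{\gamma_0}|\,\phi'(0)$.
\end{proof}

\end{document}
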